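# A Tower-Type Bound for the Two-Dimensional Szemerédi Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We prove that for every finite set $X\subset\mathbb Z^2$, a subset of $\{1,\dots,N\}^2$ of density $\delta$ contains a homothetic copy of $X$ once $N$ exceeds a tower of twos of height $O_X(\log(2/\delta))$. This is the first bound of tower type that applies to all planar patterns, and it is new even for the colouring version of the problem. The best previous bounds iterate the tower function a number of times that grows with $X$. The proof does not use hypergraph regularity.*

## §1. Introduction.

Write $[N]$ for $\{1,\dots,N\}$. By a *copy* of a finite set $X\subset\mathbb Z^r$ we mean a set $a+dX$ with $a\in\mathbb Z^r$ and $d$ a positive integer. The multidimensional Szemerédi theorem, due to Furstenberg and Katznelson [FK], is the following statement.

**Theorem 1.1.** *Let $X\subset\mathbb Z^r$ be finite and let $\delta>0$. If $N$ is sufficiently large, then every subset of $[N]^r$ of size at least $\delta N^r$ contains a copy of $X$.*

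The original proof gives no value for $N$. The first explicit bounds came from the hypergraph regularity method of Gowers [G2] and of Nagle, Rödl, Schacht and Skokan [NRS, RS]. They lie at a level of the Ackermann hierarchy that grows with $|X|$, and Moshkovitz and Shapira [MS] showed that the underlying regularity lemmas really do require this.

Shelah [Sh2] has recently given a primitive recursive bound, by way of the density Hales–Jewett theorem. For fixed $X$ it composes the tower function with itself about $|X|$ times. So does his earlier bound [Sh1] for the colouring version of Theorem 1.1, which is Gallai's theorem.

Far more is known in special cases. In one dimension Gowers [G1] obtained a doubly exponential bound, which has since been improved [LSS2, O]. For three non-collinear points Shkredov [Shk] obtained a doubly exponential bound, and Jaber, Liu, Lovett, Ostuni and Sawhney [JLLOS] a quasipolynomial one. Peluse [P] has treated L-shapes in a finite field model. The two-dimensional arguments depend closely on the particular pattern, and do not apply to an $m\times m$ grid, for instance.

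Our main result shows that in the plane a single tower suffices for every pattern. Let $\mathrm{tow}(t)$ denote a tower of twos of height $\lceil t\rceil$.

**Theorem 1.2.** *For every finite $X\subset\mathbb Z^2$ there is a constant $C$ with the following property. If $0<\delta\le1$ and $N\ge \mathrm{tow}(C\log(2/\delta))$, then every subset of $[N]^2$ of size at least $\delta N^2$ contains a copy of $X$.*

Taking the largest colour class, we obtain a bound for Gallai's theorem.

**Corollary 1.3.** *If $N\ge\mathrm{tow}(C\log 2r)$, then every $r$-colouring of $[N]^2$ contains a monochromatic copy of $X$.*

One would like a tower whose height is independent of $\delta$, and one would like it in every dimension. We prove neither of these things.

The closest earlier argument is Tao's quantitative ergodic proof of Szemerédi's theorem [T]. Our "basic functions" are a directional version of his uniformly almost periodic functions, which in turn model the compact extensions of [FK]. Both those papers appeal to a colouring theorem, and our main task is to do without such an appeal.

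We have borrowed several other ideas. Colour focusing goes back to van der Waerden. Keeping one-dimensional weights and making them pseudorandom is Shkredov's idea. The compactness of the rows of an iterated kernel was exploited by Lovász and Szegedy [LS]. In §8 we use the averaging trick of Varnavides [V], a duality argument of the kind surveyed in [G3], and Fox's idea [F] of using entropy to make the height of a tower logarithmic. The one deep result we assume is Gowers's local inverse theorem for the uniformity norms.

## §2. An informal description of the argument.

This section is not needed for the proof, but it may make the definitions easier to read.

A standard decomposition reduces Theorem 1.2 to a problem about structured functions $F$. We need a random copy of $X$, each of whose points is almost uniformly distributed, on which $F$ is almost constant. If the cost of this is a bounded number of exponentials in the complexity of $F$, then the final bound is a tower.

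A typical example is $F(x,y)=\cos(2\pi\theta(y)x)$, where $\theta$ is arbitrary. On each row this function is almost periodic. We need $d$ to be an almost period on all the rows that the pattern meets, but which rows these are depends on $d$. The usual solution is to make some simpler functions constant on a huge grid and apply Gallai's theorem there. That is of no use if one is trying to improve the bound in Gallai's theorem.

Instead we add the points of $X$ one at a time, by colour focusing. This normally gives Ackermann bounds, because each step vastly increases the number of colours needed at the next. Here that does not happen. Once the simpler functions are constant, the values of $F$ at any number of points of a row are almost determined by a few of them. So we can carry along a huge random sample from the row without increasing the number of colours. The sample lets us aim for any event we like, however rare, and it also keeps the distribution of the points correct.

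Since the argument for one level of structure uses the level below a very large number of times, it must return an object only polynomially more complicated than the one it was given. Colour focusing does not do this, because the event it produces is too rare. We repair that in §7, by showing that a rare event defined by $F$ becomes fairly common after conditioning on simpler functions.

## §3. Notation and definitions.

### 3.1. Conventions.

By enlarging $X$ we may assume that $X=-X$ and that $X$ contains $0$ and $(1,0)$. Let $k=|X|$ and $S=\binom k2$. For each pair of points of $X$ choose a primitive integer vector parallel to their difference, and list these vectors, with repetitions, as $v_1,\dots,v_S$.

The letter $C$ and all implied constants depend on $X$ only. We write $E(t)$ for the result of applying the exponential function to $t$ a number of times that depends on $X$ only. Both $C$ and $E$ may change from line to line.

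Until the final proof, $N$ is a large prime and $G=\mathbb Z_N^2$. Functions on $G$ are also regarded as periodic functions on $\mathbb Z^2$. Distances between probability distributions are in total variation. If $\mathbf F$ is a list of functions, then $|\mathbf F(x)-\mathbf F(y)|$ is the largest difference between corresponding values.

### 3.2. Box norms and basic functions.

For $f:G\to[-1,1]$ define $[f]_0=\mathbb E_xf(x)$ and
$$[f]_s=\mathbb E_{h\in\mathbb Z_N}\,[\,f\cdot f(\cdot+hv_s)\,]_{s-1}.$$
Thus $[f]_S^{1/2^S}$ is the box norm of $f$ in the directions $v_1,\dots,v_S$.

**Lemma 3.1.** *Let $f_w:G\to[-1,1]$ for $w\in X$, and let $w_0\in X$. Then*
$$\Bigl|\mathbb E_{x,d}\prod_{w\in X}f_w(x+wd)\Bigr|\le [f_{w_0}]_S^{1/2^S}.$$

**Proof.** Substitute $d=\sum_{w\ne w_0}d_w$ and $x=y-\sum_{w\ne w_0}d_ww$. For $w\neq w_0$ the point $x+wd$ does not involve $d_w$. So $k-1$ applications of the Cauchy–Schwarz inequality bound the left-hand side by the box norm of $f_{w_0}$ in the directions $w-w_0$. A box norm does not depend on the order of its directions, and by Cauchy–Schwarz it can only increase when a direction is added. $\square$

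Call a function *$0$-basic* if it is a constant in $[-1,1]$. Whenever $s$-basic functions have been defined, let $\mathcal A_s$ be their convex hull. For $s\ge1$, an *$s$-kernel* is a function $K:G\times\mathbb Z_N\to[-1,1]$ such that $K(\cdot,h)\in\mathcal A_{s-1}$ for every $h$ and $K(x+hv_s,-h)=K(x,h)$. It defines an operator
$$Kg(x)=\mathbb E_hK(x,h)g(x+hv_s).$$
This acts separately on each line of $G$ in direction $v_s$. On each such line it is self-adjoint, with Hilbert–Schmidt norm at most $1$.

A function is *$s$-basic* if it equals $K^4g$ for some $s$-kernel $K$ and some $g:G\to[-1,1]$. By induction, $\mathcal A_s$ is compact, convex and symmetric, and contains the constant $1$. Also, the $s$-basic functions are preserved by the substitutions $x\mapsto a+ex$ with $e\ne0$.

**Lemma 3.2.** *For every $f:G\to[-1,1]$ there is an $s$-basic $F$ with $\langle f,F\rangle\ge|[f]_s|^{4^s}$.*

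**Proof.** This is clear for $s=0$. For $s\ge 1$, apply the case $s-1$ to $f\cdot f(\cdot+hv_s)$ to obtain a function $\Phi_h$ for each $h$. Put $K(x,h)=\frac12(\Phi_h(x)+\Phi_{-h}(x+hv_s))$. This is an $s$-kernel, and $\langle f,Kf\rangle\ge|[f]_s|^{4^{s-1}}$ by Jensen's inequality. Two applications of Cauchy–Schwarz give $\langle f,K^4f\rangle\ge\langle f,Kf\rangle^4$. $\square$

### 3.3. Cells.

A *grid of side $m$* is a set $a+q[m]^2$ with $a\in\mathbb Z^2$ and $q$ a positive integer. Fix a large integer $n$. Let $0\le s\le S$ and let $c=(c_{-1},c_0,\dots,c_s)$ be a sequence of numbers that are all at least $2$.

A *cell of level $s$ and complexity $c$* is a probability measure on $\mathbb Z^2$ proportional to
$$1_Q(x)\exp(-\phi_0(x)-\dots-\phi_s(x)),$$
where the following conditions hold.

(i) $Q$ is a grid of side at least $n^{1/c_{-1}}$.

(ii) $\phi_0$ is a sum of $S$ functions from $\mathbb Z^2$ to $[0,c_0]$, the $j$th of which is constant on each line in direction $v_j$.

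(iii) For $1\le i\le s$ we have $\phi_i=U_i(F_1,\dots,F_T)$, where $T\le c_i$, the functions $F_j$ are $i$-basic, and $U_i:[-1,1]^T\to[0,c_i]$ is $c_i$-Lipschitz in the maximum norm.

A translate of a cell is a cell of the same complexity. We shall often choose a cell at random, together with some other data, and then draw a point $x$ from it. Probabilities then refer to both stages.

### 3.4. Controlled constructions.

Let $P\ge2$. A construction that starts from a cell of level $s$ and complexity $c$ is *$P$-controlled* if it can be carried out whenever $n\ge E(P+c_{-1}+\dots+c_s)$, and every cell it produces has level $s$ and a complexity $c'$ with
$$c_i'\le c_i^{\,E(P+c_{i+1}+\dots+c_s)}\qquad(-1\le i\le s).$$
The important feature is that the exponent does not depend on $c_i$ or on any lower entry.

**Lemma 3.3.** *A succession of at most $E(P)$ constructions, each $E(P)$-controlled with the same function in the definition, is $P$-controlled.*

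**Proof.** We use downward induction on $i$. Suppose that the entries with index greater than $i$ stay below $E(P+c_{i+1}+\dots+c_s)$ throughout. Then each step raises the $i$th entry to a power of at most this form, and the product of $E(P)$ such powers has the same form. In particular the $i$th entry stays below $E(P+c_i+\dots+c_s)$, which continues the induction. These bounds also show that $n$ is large enough for every step. $\square$

Each use of this lemma increases the height of $E$. That does no harm, since all our inductions have length at most $S$ or $k$.

We can now state the result that occupies most of the paper.

**Theorem 3.4.** *Let $\mu$ be a cell of level $s$ and let $0<\eta<1/2$. There is a $(1/\eta)$-controlled construction of a random pair $(d,\mu')$, where $d$ is a positive integer and $\mu'$ is a cell, with the following property. If $x$ is drawn from $\mu'$, then for every $w\in X$ the law of $x+wd$ is within $\eta$ of $\mu$.*

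We prove this by induction on $s$.

## §4. Cells of level zero.

We use two known facts about the uniformity norms. The first is the local inverse theorem. For balanced functions of sets it is essentially Theorem 18.1 of [G1]. In the form below it follows from the inverse theorem [LSS1, Theorem 1.2], together with the decomposition of an interval into progressions on which a nilsequence is almost constant [LSS2, Lemma 2.1].

**Theorem 4.1.** *Fix $u$, and allow the height of $E$ to depend on $u$. Let $I$ be an interval of integers with $|I|\ge E(1/\alpha)$, and let $f:I\to[-1,1]$ satisfy $\|f\|_{U^u(I)}\ge\alpha$. Then, with $\beta=1/E(1/\alpha)$, there is a partition of $I$ into at most $|I|^{1-\beta}$ arithmetic progressions $P$ such that $\sum_P|\sum_{t\in P}f(t)|\ge\beta|I|$.*

The second is the generalized von Neumann inequality [GW, Theorem 2.3]. If $p$ is prime, $\psi_1,\dots,\psi_{u'}$ are pairwise linearly independent linear forms on $\mathbb Z_p^4$ with $u'\le u$, and $|h_i|\le1$, then
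$$\Bigl|\mathbb E\prod_i h_i\circ\psi_i\Bigr|\le\min_i\|h_i\|_{U^u(\mathbb Z_p)}.$$

Let $\ell_1,\dots,\ell_J$ be primitive linear forms on $\mathbb Z^2$, one vanishing on each of the distinct directions among the $v_j$. A cell $\mu$ of level zero is proportional to $1_Q\prod_jg_j\circ\ell_j$, where $\tau\le g_j\le1$ and $\tau=e^{-Sc_0}$. Put $u=2Jk+4$.

Given a grid $R=a+q[m]^2$, let $I_j$ be the smallest interval containing $\ell_j([m]^2)$, and let
$$f_j(t)=g_j(\ell_j(a)+qt)-\mathbb E_R\,g_j\circ\ell_j.$$
Call $R$ *$\alpha$-regular* if $\|f_j\|_{U^u(I_j)}\le\alpha$ for every $j$.

**Lemma 4.2.** *If $Q$ has side $M\ge E(1/\alpha)$, then all but $\alpha|Q|$ of its points can be partitioned into $\alpha$-regular grids of side at least $M^{1/E(1/\alpha)}$.*

**Proof.** Consider an irregular grid, which we may take to be $[m]^2$. Apply Theorem 4.1 to an offending function $f=f_j$, and write $\ell=\ell_j$ and $I=I_j$.

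Let $\omega(t)$ be the number of $x\in[m]^2$ with $\ell(x)=t$. Then $|\omega(t)-\omega(t')|\le C(1+|t-t'|)$, and $\omega(t)\ge\beta m/C$ except for at most $\beta|I|/4$ values of $t$ near the ends of $I$. Cut $I$ into intervals whose length is a small constant multiple of $\beta^2m$, and cut the progressions accordingly. This does not decrease $\sum_P|\sum_Pf|$, and $\omega$ is now almost constant on each piece. It follows that
$$\sum_P\Bigl|\sum_{x\in[m]^2,\ \ell(x)\in P}f(\ell(x))\Bigr|\ge\beta^2m^2/C .$$

The pieces with fewer than $m^{\beta/2}$ terms account for a proportion $O(\beta^{-2}m^{-\beta/2})$ of the points. A longer piece $P$ has common difference $q\le Cm^{1-\beta/2}$. Tile $\mathbb Z^2$ with translates of $q[m']^2$, where $m'=\lfloor m^{\beta/4}\rfloor$, and keep those that lie in $\{x\in[m]^2:\ell(x)\in P\}$. A point of this set is missed only if it is within $qm'$ of the boundary of $[m]^2$, or if $\ell(x)$ is among the first or last $Cm'$ terms of $P$.

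We have therefore partitioned all but a proportion $O(\beta^{-2}m^{-\beta/4})$ of $[m]^2$ into grids of side $m'$. On these grids the mean of $f\circ\ell$ has average modulus at least $\beta^2/C$.

Now start with $Q$, and as long as the irregular grids cover at least $\alpha|Q|/2$ points, refine them all in this way. The quantity
$$\sum_j\sum_R\frac{|R|}{|Q|}\bigl(\mathbb E_R\,g_j\circ\ell_j\bigr)^2$$
is at most $J$, and it increases by at least $\alpha\beta^4/C$ each time. So the process stops after at most $C/\alpha\beta^4$ rounds. Since $M$ is large, fewer than $\alpha|Q|/2$ points are lost on the way. $\square$

**Proof of Theorem 3.4 for $s=0$.** Let $\gamma=(\eta\tau)^C$ and $\alpha=\gamma^4$, with $C$ large. By Lemma 4.2, $\mu$ is within $\alpha\tau^{-J}$ of a mixture of its normalized restrictions to $\alpha$-regular grids. So it is enough to treat one such grid, which we rescale to be $R=[m]^2$.

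Let $R'$ be obtained from $R$ by removing a border of width $C\gamma m$, so that $R'+dX\subset R$ whenever $1\le d\le\gamma m$. Let $R''$ be obtained by removing a border twice as wide. Choose $x\in R'$ and $1\le d\le\gamma m$ with probability proportional to
$$\prod_j\ \prod_{t\in\ell_j(X)}g_j(\ell_j(x)+td).$$
The law of $x$ given $d$ is a cell. Its complexity satisfies $c_0'\le kc_0$ and $c_{-1}'\le c_{-1}E(c_0+1/\eta)$, so the construction is controlled.

Fix $w\in X$ and let $y=x+wd$. The probability that $y\notin R''$ is $O(\gamma\tau^{-Jk})$. On $R''$ the law of $y$ is proportional to $\Psi(y)\prod_jg_j(\ell_j(y))$, where
$$\Psi(y)=\mathbb E_d\prod_j\ \prod_{t\in\ell_j(X-w)\setminus\{0\}}g_j(\ell_j(y)+td).$$
Let $\Psi_0\ge\tau^{Jk}$ be the same product with each $g_j$ replaced by the mean of $g_j\circ\ell_j$ on $R$.

Expand $\mathbb E_{y\in R''}(\Psi(y)-\Psi_0)^2$ as an average over $y=(y_1,y_2)$, $d$ and $d'$. The forms $\ell_j(y)+td$ and $\ell_j(y)+td'$ that occur, together with $y_1,y_2,d$ and $d'$, are pairwise independent. Embed the problem in $\mathbb Z_p$ for a prime $p$ that is a large multiple of $m$ in size, using the four coordinate forms to impose the ranges of the variables. Replace the $g_j$ by their means one at a time. The von Neumann inequality then gives
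$$\mathbb E_{y\in R''}(\Psi(y)-\Psi_0)^2=O(\alpha/\gamma^2)=O(\gamma^2).$$
Hence the law of $y$ is within $O(\gamma\tau^{-C})$ of the restriction of $\mu$ to $R$. $\square$

## §5. Sampling along a line.

We begin with two ways of splitting a cell into smaller ones. The first makes given functions almost constant.

**Lemma 5.1.** *Let $\nu$ be a cell of level $s$, and let $\Phi_1,\dots,\Phi_J$ take values in $[-1,1]$. Suppose that each $\Phi_j$ is either constant on the lines in one of the directions $v_i$, or an average of products of at most eight $s$-basic functions. Then there is a $(J/\eta)$-controlled construction of a random cell $\nu'$ and numbers $t_j\in[-1,1]$ such that a point $x$ drawn from $\nu'$ has law $\nu$, and*
$$\mathbb P\bigl[\max_j|\Phi_j(x)-t_j|>\eta\bigr]\le\eta .$$

**Proof.** If $\Phi_j$ is of the first kind, let $\Phi_j'=\Phi_j$. If it is of the second kind, then by random sampling and Chebyshev's inequality there is an average $\Phi'_j$ of $\lceil 8J/\eta^3\rceil$ of the products such that $\nu(|\Phi_j-\Phi_j'|>\eta/2)\le\eta/2J$.

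Draw $x$ from $\nu$. Let $t_j$ be $\Phi_j'(x)$ plus independent noise with density proportional to $e^{-\lambda|t|}$, where $\lambda=(2/\eta)\log(2J/\eta)$, and then truncate $t_j$ to $[-1,1]$. The probability estimate follows. The law of $x$ given the $t_j$ is proportional to $\nu(x)\exp(-\lambda\sum_j|\Phi_j'(x)-t_j|)$. This is a cell, and the entries $c_0$ and $c_s$ have increased by at most $E(J/\eta)$. $\square$

**Lemma 5.2.** *Let $\nu$ be a cell and let $v$ be one of the $v_j$. Draw $x$ from $\nu$, and then draw $x+z_1,\dots,x+z_L$ independently from $\nu$ conditioned on the line $x+\mathbb Zv$. There is an $(L/\eta)$-controlled construction of a random cell $\nu^*$ and vectors $z_l\in\mathbb Zv$ such that drawing $x$ from $\nu^*$ reproduces the law of $(x,z_1,\dots,z_L)$ to within $\eta$.*

**Proof.** Write $\nu\propto1_Qe^{-\phi}$, where $Q$ has side $M$ and $0\le\phi\le\Lambda=Sc_0+c_1+\dots+c_s$. Let $Z(x)\le M$ be the sum of $e^{-\phi}$ over $Q\cap(x+\mathbb Zv)$, and put $z_0=0$. The joint law is proportional to
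$$Z(x)^{-L}\prod_{l=0}^L1_Q(x+z_l)\,e^{-\phi(x+z_l)} .$$

Only $O(M)$ lines in direction $v$ meet $Q$. So those with $Z<Z_0=\eta e^{-\Lambda}M/C$ have total $\nu$-measure at most $\eta/4$, and we may replace $Z$ by $\max(Z,Z_0)$. The function $L\log\max(Z/Z_0,1)$ is constant on lines in direction $v$ and is at most $L(\Lambda+\log(C/\eta))$. We absorb it into $\phi_0$.

For fixed $z_1,\dots,z_L$, the point $x$ ranges over a rectangular part of $Q$. Cut this into grids of side $\lfloor\sqrt M\rfloor$ and discard what is left over. If $x$ is discarded, then some $x+z_l$ is within $\sqrt M$ steps of the boundary of $Q$. This has probability $O(Le^\Lambda/\sqrt M)$, which is at most $\eta/4$ because $n$ is large.

After renormalizing, the law of $x$ given the $z_l$ and the small grid is a cell. The entries $c_i$ with $i\ge1$ have been multiplied by at most $L+1$, and $c_{-1}$ by at most $3$. So the construction is controlled. $\square$

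The next lemma is the only place in the proof of Theorem 3.4 where the special form of basic functions matters. Notice that the numbers $m$ and $R$ depend neither on $\eta$ nor on $\nu$.

**Lemma 5.3.** *Let $s\ge1$, let $\nu$ be a cell of level $s-1$, and let $\mathbf F=(F_1,\dots,F_T)$ be a list of $s$-basic functions. Let $f_1,\dots,f_J:\mathbb Z^2\to[-1,1]$ be arbitrary, and let $0<\rho,\eta<1/2$. Put*
$$m=\lceil144/\rho^2\rceil,\qquad R=(12/\rho)^{Tm}.$$
*Then for some $L$ there is a $(TJ/\rho\eta)$-controlled construction of a random* frame, *consisting of*

- *a cell $\nu^*$, vectors $z_1,\dots,z_L$, and numbers $\theta_1,\dots,\theta_J\in[-1,1]$,*
- *a list $\mathbf H$ of $Tm$ functions of the form $F_i(\cdot+z_l)$,*
- *a partition of $[L]$ into at most $R$ classes, and a set $\Gamma\subset\mathbb Z^2$,*

*with the following properties.*

(i) *If $x$ is drawn from $\nu^*$, then $\mathbb P[x\notin\Gamma]\le\eta$, and the law of each $x+z_l$ is within $\eta$ of $\nu$.*

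(ii) *If $x\in\Gamma$, then $|\mathbb E_lf_j(x+z_l)-\theta_j|\le\eta$ for every $j$.*

(iii) *If $x,y\in\Gamma$ and $|\mathbf H(x)-\mathbf H(y)|\le\rho/2m$, then $|\mathbf F(x+z_l)-\mathbf F(y+z_l)|\le\rho$ for every $l$.*

(iv) *If $x\in\Gamma$ and $l,l'$ are in the same class, then $|\mathbf F(x+z_l)-\mathbf F(x+z_{l'})|\le\rho$.*

**Proof.** Let $v=v_s$ and $L=\lceil16J/\eta^3\rceil$, and apply Lemma 5.2 with error $\eta/4$. Let $\bar f_j(x)$ be the $\nu$-average of $f_j$ on the line $x+\mathbb Zv$, or zero if this line has measure zero. By Chebyshev's inequality, with probability at least $1-\eta/2$ every $\mathbb E_lf_j(x+z_l)$ is within $\eta/2$ of $\bar f_j(x)$.

Consider one of the functions $F=F_i$, say $F=K^4g$. For a point $y$, let $r_y$ be the function $y+hv\mapsto K(y,h)$ on the line of $G$ through $y$, and let $k_y=K^3r_y$. With the normalized inner product on that line, we have $\|r_y\|\le1$ and $F(y)=\langle k_y,g\rangle$.

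The inner product $\langle k_{x+z_l},k_{x+z_{l'}}\rangle$ is an entry of the kernel of $K^8$. As a function of $x$, it is therefore an average of products of eight $(s-1)$-basic functions. Apply Lemma 5.1 to these $TL^2$ functions and to the $\bar f_j$, with error $\eta'=\min(\eta/4,m^{-3})$. Let $\nu^*$ be the resulting cell, and let $\theta_j$ be the number assigned to $\bar f_j$.

Let $\Gamma$ be the set of $x$ that satisfy the inequalities in (ii), and at which all the inner products are within $\eta'$ of the numbers assigned to them. Then (i) and (ii) hold. If $\Gamma$ is empty there is nothing more to prove, so fix $x_0\in\Gamma$.

Return to $F$, and write $k_l$ for $k_{x_0+z_l}$. Let $\Pi$ project onto $m$ eigenvectors of $K$, on the line through $x_0$, whose eigenvalues have the largest moduli. The other eigenvalues have modulus at most $m^{-1/2}$, so $\|k_l-\Pi k_l\|\le m^{-3/2}$.

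Among the vectors $\Pi k_l$ choose a basis $(\Pi k_j)_{j\in I}$ of their span that has maximal volume. Then $|I|\le m$, and by Cramer's rule $\Pi k_l=\sum_{j\in I}a_{lj}\Pi k_j$ with $|a_{lj}|\le1$. Hence
$$\Bigl\|k_l-\sum_{j\in I}a_{lj}k_j\Bigr\|^2\le (m+1)^2m^{-3}\le4/m .$$
If $x_0$ is replaced by another point $x\in\Gamma$, with the same coefficients $a_{lj}$, then the left-hand side changes by at most $2\eta'(m+1)^2\le5/m$. Therefore, for every $x\in\Gamma$,
$$\Bigl|F(x+z_l)-\sum_{j\in I}a_{lj}F(x+z_j)\Bigr|\le3m^{-1/2}\le\rho/4 .$$
Put the functions $F(\cdot+z_j)$ with $j\in I$ into $\mathbf H$. Do this for each $F_i$, and pad the list to length $Tm$. Then (iii) follows.

Finally, the unit ball of the range of $\Pi$ can be divided into at most $(12/\rho)^m$ sets of diameter at most $\rho/2$. If $\Pi k_l$ and $\Pi k_{l'}$ lie in the same set, then $\|k_l-k_{l'}\|\le0.6\rho$. Replacing $x_0$ by $x\in\Gamma$ changes the square of this norm by at most $8\eta'$, so the norm remains at most $\rho$. The common refinement of the $T$ resulting partitions of $[L]$ satisfies (iv). $\square$

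For later use, note that (i) and (ii) imply
$$\mathbb E\,\theta_j=\mathbb E_\nu f_j+O(\eta).\tag{1}$$

## §6. Colour focusing.

In this section and the next we fix $s\ge1$ and assume Theorem 3.4 for cells of level $s-1$. We call these *lower cells*.

**Lemma 6.1.** *Let $0\in Y\subset X$, let $T$ be a positive integer and let $0<\rho<1/2$. There is a number $\kappa\ge1/E(T/\rho)$ with the following property. Let $\nu$ be a lower cell, let $\mathbf F$ be a list of $T$ functions that are $s$-basic, let $B\subset\mathbb Z^2$ be any set and let $0<\eta<1/2$. Then there is a $(T/\rho\eta)$-controlled construction of a random pair $(d,\nu')$, with $d$ a positive integer and $\nu'$ a lower cell, such that if $x$ is drawn from $\nu'$ then*

(a) *for every $w\in X$, the law of $x+wd$ is within $\eta$ of $\nu$;*

(b) *$\mathbb P\bigl[x\in B\text{ and }|\mathbf F(x+wd)-\mathbf F(x)|\le\rho\text{ for all }w\in Y\bigr]\ge\kappa\,\nu(B)-\eta$.*

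**Proof.** We use induction on $|Y|$. For $Y=\{0\}$ this is Theorem 3.4 at level $s-1$, with $\kappa=1$. Suppose that the lemma holds for $Y$, and let $u\in X\setminus Y$.

Apply Lemma 5.3 to $\nu$, $\mathbf F$ and the single function $1_B$, with a small error $\eta_1$. Write $\theta$ for $\theta_1$, and condition on the frame. Put $\rho_1=\rho/2m$, and divide $[-1,1]^{Tm}$ into $r=\lceil2/\rho_1\rceil^{Tm}$ boxes of side at most $\rho_1$. The *colour* of $x$ is the box that contains $\mathbf H(x)$. Let $\kappa_1$ be the constant that the lemma provides for $Y$, for $Tmk^r$ functions and for accuracy $\rho_1/r$.

We now choose pairs $(d_t,\nu_t)$ for $t=1,\dots,r$, starting with $\nu_0=\nu^*$ and $B_0=\mathbb Z^2$. At step $t$, apply the inductive hypothesis, with error $\eta_1$, to $\nu_{t-1}$, to $B_{t-1}$, and to all the functions $\mathbf H(\cdot+y)$ with
$$y\in d_1X+\dots+d_{t-1}X .$$
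This gives $(d_t,\nu_t)$. Let $B_t$ be the set of $x\in B_{t-1}$ such that
$$|\mathbf H(x+y+wd_t)-\mathbf H(x+y)|\le\rho_1/r\tag{2}$$
for all such $y$ and all $w\in Y$.

Draw $x$ from $\nu_r$. Repeated use of (b) gives $\mathbb P[x\in B_r]\ge\kappa_1^r-r\eta_1$. Repeated use of (a) shows that, for any fixed $w_1,\dots,w_r\in X$, the law of $x+\sum_t w_td_t$ is within $r\eta_1$ of $\nu^*$.

Put $x_t=x+u(d_1+\dots+d_t)$ for $0\le t\le r$. Independently of everything else, choose a uniformly random pair $t<t'$ from $\{0,\dots,r\}$ and a uniformly random $l\in[L]$. Let
$$d=d_{t+1}+\dots+d_{t'},$$
and let $\nu'$ be the translate of $\nu_r$ by $u(d_1+\dots+d_t)+z_l$. Thus the point drawn from $\nu'$ is $x_t+z_l$. Each $x_t+wd$ has the form $x+\sum_j w_jd_j$, so by Lemma 5.3(i), property (a) holds with error $(r+1)\eta_1$.

Two of the points $x_0,\dots,x_r$ must have the same colour. Let $\kappa=\kappa_1^r/(r+1)^2$. Given the frame, the following three things all happen with probability at least $\kappa-O(r\eta_1)-k\nu^*(\Gamma^c)$:

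- $x\in B_r$;
- $x_t$ and $x_{t'}$ have the same colour;
- $x_t+wd\in\Gamma$ for every $w\in X$.

Suppose that they do. For $w\in Y$, adding up instances of (2) gives $|\mathbf H(x_t+wd)-\mathbf H(x_t)|\le\rho_1$. The same inequality holds for $w=u$, because $x_t+ud=x_{t'}$. By Lemma 5.3(iii),
$$|\mathbf F(x_t+z_l+wd)-\mathbf F(x_t+z_l)|\le\rho\qquad(w\in Y\cup\{u\}),$$
whatever the value of $l$. By Lemma 5.3(ii), a proportion at least $\theta-\eta_1$ of the values of $l$ have $x_t+z_l\in B$.

Averaging over the frame and using (1), we find that the probability in (b) is at least $\kappa\nu(B)-O(r\eta_1)$. Take $\eta_1=\eta/Cr$. Since $r\le E(T/\rho)$, we have $\kappa\ge1/E(T/\rho)$, and the construction is controlled by Lemma 3.3. $\square$

## §7. Rare events, and the proof of Theorem 3.4.

The probability $\kappa$ is too small to use directly, since $\log(1/\kappa)$ is not polynomial in $T/\rho$. The next lemma replaces it by a much larger number. The set $D$ in the statement is a set of bad points that we wish to keep rare.

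**Lemma 7.1.** *Let $\nu$ be a lower cell, let $\mathbf F$ be a list of $T$ functions that are $s$-basic, and let $\rho$ and $R$ be as in Lemma 5.3. Let $B,D\subset\mathbb Z^2$, and let $B^+$ be the set of $y$ such that $|\mathbf F(y)-\mathbf F(x)|\le\rho$ for some $x\in B$. Suppose that $M\ge1$ and*
$$\nu(B)-M\nu(D)\ge\beta>0 .$$
*Then there is a $(TM/\rho\beta)$-controlled construction of a lower cell $\nu'$ such that*
$$\nu'(B^+)\ge\frac1{8R},\qquad\nu'(D)\le\frac{80R}{\beta M}.$$

**Proof.** Apply Lemma 5.3 with the single function $1_{B^+}$ and with $\eta=\beta/1000RM$, writing $\theta$ for $\theta_1$. Call $l$ *heavy* if its class has at least $L/2R$ elements, and *light* otherwise. At most half the indices are light. Choose $l$ uniformly, draw $x$ from $\nu^*$, and put $y=x+z_l$. The law of $y$ is within $\eta$ of $\nu$. Given the frame and $l$, it is a lower cell.

Suppose first that $\mathbb P[l\text{ is heavy and }y\in B]\ge\beta/4$. If this event occurs and $x\in\Gamma$, then $x+z_{l'}\in B^+$ for every $l'$ in the class of $l$, by (iv). Then (ii) gives $\theta\ge1/3R$. So the event $\theta\ge1/3R$, which depends only on the frame, has probability at least $\beta/5$.

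Conditionally on this event, (i) and (ii) show that $y\in B^+$ with probability at least $1/4R$. Since $\nu(D)\le1/M$, the conditional probability that $y\in D$ is at most $10/\beta M$. Hence some choice of frame and $l$ gives a cell $\nu'$ with
$$\nu'(B^+)-\frac{\beta M}{80R}\,\nu'(D)\ge\frac1{8R},$$
and we are done.

Otherwise,
$$\mathbb E\bigl[(1_B(y)-M1_D(y))\,1_{l\text{ light}}\bigr]\ge\beta-(M+1)\eta-\beta/4\ge0.7\beta .$$
Since $l$ is light with probability at most $1/2$, some choice of frame and $l$ gives a lower cell that satisfies the hypothesis with $1.4\beta$ in place of $\beta$. Start again with this cell. That can happen at most $3\log(1/\beta)$ times, so the construction is controlled by Lemma 3.3. $\square$

**Proof of Theorem 3.4 for level $s$.** Write $\mu\propto u\nu$, where $\nu$ is a lower cell and $u=e^{-\phi_s}$. Put $\Lambda=c_s$. Then $e^{-\Lambda}\le u\le1$, and $\phi_s$ is a $\Lambda$-Lipschitz function of a list $\mathbf F$ of $T\le\Lambda$ functions that are $s$-basic.

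We shall prove the following statement. Given $\epsilon>0$ and functions $f_w:\mathbb Z^2\to[-1,1]$ for $w\in X$, there is a single pair $(d,\mu')$ with
$$\sum_w\mathbb E_{y\sim\mu'}f_w(y+wd)\ge\alpha-\epsilon,\qquad\text{where }\alpha=\sum_w\mathbb E_\mu f_w ,\tag{3}$$
and the complexity of $\mu'$ is $(1/\epsilon)$-controlled, uniformly in the $f_w$.

This is enough. Indeed, associate with each such pair the $k$-tuple of laws of the points $y+wd$, restricted to the finite support of $\mu$. By the separation theorem, (3) implies that $(\mu,\dots,\mu)$ is within $\ell_1$-distance $2\epsilon$ of a convex combination of these tuples. That combination is the random pair we want.

Put $\rho=\epsilon/C\Lambda$ with $C$ large, let $m$ be as in Lemma 5.3, and put $\rho_2=\rho/8m$. Let $\kappa$ be the constant of Lemma 6.1 for $Y=X$, for $Tm$ functions and for accuracy $\rho_2$. Let $R$ be the constant of Lemma 7.1 for $kTm$ functions and accuracy $\rho_2$. Then $\log R\le(\Lambda/\epsilon)^C$, so we can choose $\lambda\le(\Lambda/\epsilon)^C$ with
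$$8Re^{\Lambda-\lambda\rho_2}\le\epsilon/10k .\tag{4}$$
Next choose $M\ge 1$ so that
$$8Re^{\Lambda+3\lambda\rho_2}\cdot\frac{160R}{\kappa M}\le\epsilon/10k .\tag{5}$$
Finally let $\eta$ be sufficiently small in terms of all these numbers. We may take $M$ and $1/\eta$ to be at most $E(\Lambda/\epsilon)$.

Apply Lemma 5.3 to $\nu$ and $\mathbf F$, with parameters $\rho$ and $\eta$, and with the functions $u$ and $f_wu$. Call the corresponding numbers $\theta$ and $\theta_w$. By (1), the expectation of $\sum_w\theta_w-\alpha\theta$ is $O(\eta)$. Also, $\nu^*(\Gamma^c)\le\sqrt\eta$ with probability at least $1-\sqrt\eta$. So we can fix a frame such that
$$\sum_w\theta_w\ge\alpha\theta-O(\sqrt\eta),\qquad\nu^*(\Gamma^c)\le\sqrt\eta .\tag{6}$$

For a given $d$, put
$$\Delta(x)=\max_{w\in X}|\mathbf H(x+wd)-\mathbf H(x)|,\qquad D=\{x:x+wd\notin\Gamma\text{ for some }w\in X\}.$$
Apply Lemma 6.1 to $\nu^*$ and $\mathbf H$, with $Y=X$, $B=\mathbb Z^2$, accuracy $\rho_2$ and error $\eta$. Then $\Delta(x)\le\rho_2$ with probability at least $\kappa-\eta$, while $x\in D$ with probability $O(\sqrt\eta)$. So we can fix $d$ and a lower cell $\nu_1$ with
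$$\nu_1(\Delta\le\rho_2)-M\nu_1(D)\ge\kappa/2 .$$
Now apply Lemma 7.1 to the $kTm$ functions $\mathbf H(\cdot+wd)$, with accuracy $\rho_2$ and $B=\{\Delta\le\rho_2\}$. We obtain a lower cell $\nu_2$ with
$$\nu_2(\Delta\le3\rho_2)\ge1/8R,\qquad\nu_2(D)\le160R/\kappa M .$$

Choose $x\in\mathbb Z^2$ and $l\in[L]$ with probability proportional to
$$\nu_2(x)\,e^{-\lambda\Delta(x)}\,u(x+z_l),$$
and put $y=x+z_l$. The sum of this weight over $x$, averaged over $l$, is at least $e^{-\Lambda-3\lambda\rho_2}/8R$. So by (4) and (5), with probability at least $1-\epsilon/5k$ we have both $\Delta(x)\le4\rho_2=\rho/2m$ and $x\notin D$.

Fix such an $x$, and fix $w\in X$. By Lemma 5.3(iii),
$$|\phi_s(x+wd+z_l)-\phi_s(x+z_l)|\le\Lambda\rho\qquad\text{for every }l .$$
The conditional law of $l$ is proportional to $u(x+z_l)$, so it is within $O(\Lambda\rho)$ of the law proportional to $u(x+wd+z_l)$. Lemma 5.3(ii), applied at the point $x+wd\in\Gamma$, now shows that the conditional expectation of $f_w(y+wd)$ is
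$$\theta_w/\theta+O(\Lambda\rho+e^\Lambda\eta).$$
Here we have used the fact that $\theta\ge e^{-\Lambda}-\eta$. Summing over $w$, using (6), and allowing for the exceptional values of $x$, we get $\mathbb E\sum_wf_w(y+wd)\ge\alpha-\epsilon$.

So there is a value of $l$ for which the conditional law $\mu'$ of $y$ satisfies (3). This law is proportional to
$$\nu_2(y-z_l)\exp\bigl(-\lambda\Delta(y-z_l)-\phi_s(y)\bigr).$$
The exponent depends on at most $T+kTm$ functions that are $s$-basic, and its range and Lipschitz constant are at most $2\lambda+\Lambda$. Thus $\mu'$ is a cell of level $s$ with
$$c_s'\le(\Lambda/\epsilon)^C\le c_s^{E(1/\epsilon)}.$$
The cell $\nu_2$ was obtained from $\nu$ by three $E(c_s+1/\epsilon)$-controlled constructions, so the other entries of the complexity satisfy the required bounds too. $\square$

## §8. Counting copies of $X$.

We first put Theorem 3.4 into a form that does not mention cells.

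**Lemma 8.1.** *Let $K\ge1$, let $0<\eta<1/2$, let $\phi\in K\mathcal A_S$, and suppose that $N\ge E(K/\eta)$. There is a random pair $(x,d)\in G\times\mathbb Z_N$ with the following properties.*

(i) *Its law is at most $E(K/\eta)$ times the uniform measure.*

(ii) *For each $w\in X$, the law of $x+wd$ is within $\eta$ of uniform.*

(iii) *With probability at least $1-\eta$, we have $|\phi(x+wd)-\phi(x)|\le1$ for all $w\in X$.*

**Proof.** Let $\eta_1=\eta/CK$ and $n=E(K/\eta)<N$. Choose $a\in G$ and $e\in\mathbb Z_N\setminus\{0\}$ uniformly. The function $\Phi(z)=\phi(a+ez)/K$ belongs to $\mathcal A_S$, and the uniform measure on $[n]^2$ is a cell of level $S$ and complexity $(2,\dots,2)$. Apply Lemma 5.1 to this cell and $\Phi$, and then apply Theorem 3.4 to the resulting cells, both times with error $\eta_1$.

We obtain a random pair $(z,d_0)$ such that each $z+wd_0$ has law within $\eta_1$ of uniform on $[n]^2$. Moreover, with probability $1-O(\eta_1)$, all these points lie in $[n]^2$ and the values of $\Phi$ at them differ by at most $2\eta_1$. Condition on this event, separately for each $(a,e)$. Then $z\in[n]^2$ and $1\le d_0\le n$.

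Put $x=a+ez$ and $d=ed_0$. Properties (ii) and (iii) are immediate. A given value of $(x,d)$ can arise from at most $n^3$ pairs $(a,e)$, one for each value of $(z,d_0)$, and this gives (i). $\square$

**Theorem 8.2.** *Let $A\subset G$ have density $\delta\le1/2$, and let $W=\mathrm{tow}(C\log(1/\delta))$. If $N\ge W$, then*
$$\mathbb E_{x,d}\prod_{w\in X}1_A(x+wd)\ge1/W .$$

**Proof.** Let $f=1_A$, and let $\|\cdot\|$ be the norm on the span of $\mathcal A_S$ whose unit ball is $\mathcal A_S$. Put $\psi(t)=\log(1+e^t)$ and $\sigma=\psi'$, and define
$$\mathcal L(\phi)=\mathbb E_x\bigl[\psi(\phi(x))-f(x)\phi(x)\bigr]\ge0 .$$
Let $\mathcal L_K$ be the minimum of $\mathcal L$ on $K\mathcal A_S$.

Put $K_0=1+\log(1/\delta)$. The constant function $\log(\delta/(1-\delta))$ shows that $\mathcal L_{K_0}\le2\delta\log(1/\delta)$. Let $K_{j+1}=E(K_j/\delta)$, for a fixed $E$ of sufficiently large height, and let $\epsilon=1/1000k$. For some $j\le C\log(1/\delta)$ we must have
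$$\mathcal L_{K_j}-\mathcal L_{K_{j+1}}\le\epsilon\delta .$$
Write $K=K_j$ and $\eta=1/K_{j+1}$. Note that $1/\eta\le\mathrm{tow}(C\log(1/\delta))$.

Let $\phi$ minimize $\mathcal L$ on $K\mathcal A_S$, and let $\phi'$ minimize $\mathcal L(\phi')+\eta\|\phi'\|$. Put $g=\sigma(\phi)$ and $g'=\sigma(\phi')$. Comparing $\phi'$ with $0$ gives $\|\phi'\|\le1/\eta$, so $\mathcal L(\phi)-\mathcal L(\phi')\le\epsilon\delta$. Perturbing $\phi'$ by a small multiple of a function in $\mathcal A_S$, or of $\phi'$ itself, gives
$$|\langle f-g',F\rangle|\le\eta\quad(F\in\mathcal A_S),\qquad\langle f-g',\phi'\rangle\ge0 .\tag{7}$$

The quantity $\psi(a)-\psi(b)-\sigma(b)(a-b)$ is the relative entropy between the Bernoulli distributions with means $\sigma(b)$ and $\sigma(a)$. It is therefore at least $(\sqrt{\sigma(a)}-\sqrt{\sigma(b)})^2$. Hence, by (7),
$$\mathbb E\bigl(\sqrt g-\sqrt{g'}\bigr)^2\le\mathcal L(\phi)-\mathcal L(\phi')+\langle f-g',\phi-\phi'\rangle\le\epsilon\delta+\eta K\le2\epsilon\delta .$$
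Since $\mathbb Eg'\ge\delta-\eta$, it follows that $\mathbb Eg\ge\delta/2$. It also follows that the set $D=\{g'<g/4\}$ satisfies $\mathbb E\,g1_D\le8\epsilon\delta$.

Choose $(x,d)$ by applying Lemma 8.1 to $\phi$ with error $\epsilon\delta$. Let $\mathcal E$ be the event that, for every $w\in X$, we have $|\phi(x+wd)-\phi(x)|\le1$ and $x+wd\notin D$. The first of these conditions implies that $g(x+wd)$ and $g(x)$ differ by a factor of at most $3$. So
$$\mathbb E\,g(x)1_{\mathcal E}\ge\delta/2-2\epsilon\delta-3k\cdot9\epsilon\delta\ge\delta/4 .$$
On $\mathcal E$ we have $g'(x+wd)\ge g(x)/12$ for every $w$. By Jensen's inequality, the expectation of $\prod_wg'(x+wd)$ is at least $(\delta/48)^k$. By Lemma 8.1(i), its average over *uniform* $x$ and $d$ is at least $1/E(K/\delta)$, where this $E$ does not depend on how we defined $K_{j+1}$.

Finally, (7) and Lemma 3.2 give $[f-g']_S\le\eta^{1/4^S}$. By Lemma 3.1, replacing the $k$ copies of $g'$ by $f$, one at a time, changes the uniform average by at most $k\eta^{1/8^S}$. If the height in the definition of $K_{j+1}$ is large enough, then this is less than half our lower bound, and what remains is at least $\eta$. $\square$

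**Proof of Theorem 1.2.** Let $A\subset[N]^2$ have size at least $\delta N^2$, where $N$ is now any large integer. Choose a prime $p$ between $CN$ and $2CN$, and regard $A$ as a subset of $\mathbb Z_p^2$. Its density lies between $\delta/4C^2$ and $1/2$.

The pairs with $d=0$ contribute at most $1/p$ to the average in Theorem 8.2. So if $N\ge\mathrm{tow}(C'\log(2/\delta))$ for a suitable $C'$, then there are $x$ and $d\ne0$ with $x+dX\subset A$ modulo $p$. Since $X$ contains $0$ and $(1,0)$, the residue $d$ is represented by an integer of modulus less than $N$. As $C$ is large, there is no wrap-around, and $x+dX\subset A$ holds in $\mathbb Z^2$. Since $X=-X$, we may take $d$ to be positive. $\square$

## Concluding Remarks.

The tower in Theorem 1.2 has a single source, the sequence $K_j$ in the proof of Theorem 8.2. Everything before that costs a number of exponentials that depends only on $X$. To obtain a tower of bounded height by this route, one would need a version of Lemma 3.2 that works relative to a cell, and whose top-level complexity is independent of the lower entries $c_i$.

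The dimension matters only in §4, where we use the fact that a function on $\mathbb Z^2$ that is constant along a direction is a function of one variable. In $\mathbb Z^r$ one would have to treat arbitrary functions of $r-1$ variables at a cost of boundedly many exponentials. We have not been able to do that.

## References.

[F] J. Fox, *A new proof of the graph removal lemma*, Ann. of Math. **174** (2011), 561–579.

[FK] H. Furstenberg and Y. Katznelson, *An ergodic Szemerédi theorem for commuting transformations*, J. Analyse Math. **34** (1978), 275–291.

[G1] W. T. Gowers, *A new proof of Szemerédi's theorem*, Geom. Funct. Anal. **11** (2001), 465–588.

[G2] W. T. Gowers, *Hypergraph regularity and the multidimensional Szemerédi theorem*, Ann. of Math. **166** (2007), 897–946.

[G3] W. T. Gowers, *Decompositions, approximate structure, transference, and the Hahn–Banach theorem*, Bull. London Math. Soc. **42** (2010), 573–606.

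[GW] W. T. Gowers and J. Wolf, *The true complexity of a system of linear equations*, Proc. London Math. Soc. **100** (2010), 155–176.

[JLLOS] M. Jaber, Y. P. Liu, S. Lovett, A. Ostuni and M. Sawhney, *Quasipolynomial bounds for the corners theorem*, arXiv:2504.07006.

[LSS1] J. Leng, A. Sah and M. Sawhney, *Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm*, arXiv:2402.17994.

[LSS2] J. Leng, A. Sah and M. Sawhney, *Improved bounds for Szemerédi's theorem*, arXiv:2402.17995.

[LS] L. Lovász and B. Szegedy, *Szemerédi's lemma for the analyst*, Geom. Funct. Anal. **17** (2007), 252–270.

[MS] G. Moshkovitz and A. Shapira, *A tight bound for hypergraph regularity*, arXiv:1907.07639.

[NRS] B. Nagle, V. Rödl and M. Schacht, *The counting lemma for regular $k$-uniform hypergraphs*, Random Structures Algorithms **28** (2006), 113–179.

[O] OpenAI, *Quasipolynomial bounds for arithmetic progressions*, preprint (2026), github.com/openai/math.

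[P] S. Peluse, *Subsets of $\mathbb F_p^n\times\mathbb F_p^n$ without L-shaped configurations*, Compositio Math. **160** (2024), 176–236.

[RS] V. Rödl and J. Skokan, *Regularity lemma for $k$-uniform hypergraphs*, Random Structures Algorithms **25** (2004), 1–42.

[Sh1] S. Shelah, *Primitive recursive bounds for van der Waerden numbers*, J. Amer. Math. Soc. **1** (1988), 683–697.

[Sh2] S. Shelah, *Hales–Jewett numbers revisited*, arXiv:2607.14732.

[Shk] I. D. Shkredov, *On a generalization of Szemerédi's theorem*, Proc. London Math. Soc. **93** (2006), 723–760.

[T] T. Tao, *A quantitative ergodic theory proof of Szemerédi's theorem*, Electron. J. Combin. **13** (2006), R99.

[V] P. Varnavides, *On certain sets of positive density*, J. London Math. Soc. **34** (1959), 358–360.
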